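\documentclass[12pt,a4paper]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=2cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}[defi]{Remark}
\theoremstyle{plain}
\newtheorem{teo}[defi]{Theorem}
\newtheorem{lemma}[defi]{Lemma}
\newtheorem*{teorema}{Theorem}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\he}{\mathbb{H}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\ve}{\varepsilon}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\step}[2]{\medskip\emph{Step #1: #2.}\par\noindent}

\title[Rectifiability without lower density bounds]{Rectifiability without lower density bounds in Heisenberg and Carnot groups}
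\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in low codimension, a subset of a Heisenberg group with finite measure is rectifiable if and only if it has approximate tangent subgroups almost everywhere. This removes the lower density assumption from a theorem of Mattila, Serapioni and Serra Cassano. We also prove an Azzam--Tolsa type criterion in every Carnot group.
\end{abstract}

\maketitle

\section{Introduction}

Rectifiable subsets of Euclidean spaces can be recognized by looking at small balls around their points. Two fundamental criteria of this kind are collected in the following statement.

\begin{teorema}
Let $E\subset\R^N$ be a Borel set with $\Ha^m(E)<\infty$. The following are equivalent:
\begin{enumerate}
\item[(i)] $E$ is $m$-rectifiable;
\item[(ii)] $E$ has an approximate tangent $m$-plane at almost every point;
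\item[(iii)] for almost every $x\in E$,
\[
\int_0^1\Big(\inf_L\frac1{r^{m+2}}\int_{E\cap B(x,r)}\dist(y,L)^2\,d\Ha^m(y)\Big)\frac{dr}r<\infty,
\]
the infimum being taken over affine $m$-planes.
\end{enumerate}
\end{teorema}

Criterion (ii) goes back to Besicovitch and Federer, see \cite{Fed,Mat95}. Criterion (iii) is due to Tolsa \cite{To} and to Azzam and Tolsa \cite{AT}; see also \cite{ENV}. Neither of them assumes that $E$ has positive lower density. This is their delicate point, since both conditions say very little at the scales where $E$ is sparse. When the lower density is positive, (ii) implies (i) by an elementary argument, and (iii) implies (i) by an earlier theorem of Pajot \cite{Pa}.

\medskip

In the Heisenberg group $\he^n$, rectifiable sets of codimension $k\le n$ were introduced by Franchi, Serapioni and Serra Cassano \cite{FSSC01,FSSC07} by means of level sets of maps with continuous horizontal derivatives. Vittone \cite{Vi} proved that intrinsic Lipschitz graphs lead to the same notion. Mattila, Serapioni and Serra Cassano \cite{MSSC} characterized these sets by approximate tangent subgroups, but only among sets of positive lower density, and they left open whether this restriction is needed; see also \cite[Chapter 8]{Mat23}. Antonelli and Merlo \cite{AM1,AM2} later developed a theory of flat tangent measures in all Carnot groups. Their hypothesis prescribes the normalized blow-ups at every small scale, which is more than an approximate tangent does. The analogous problem in the parabolic space, whose group law is commutative, was solved in \cite{Mat22}. Higher order rectifiability in Carnot groups is studied in \cite{IM}.

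Concerning (iii), vertical $\beta$-numbers were introduced in \cite{CFO}. Chousionis, Li and Young \cite{CLY} proved that they satisfy a square Carleson estimate on intrinsic Lipschitz hypersurfaces of $\he^n$, $n\ge2$; see \cite{HJ} for further results on Ahlfors regular sets. Square function criteria are available for one-dimensional measures in Carnot groups \cite{BLZ} and, very recently, in the parabolic space \cite{BGHH,Koi}. We know of no counterpart of the Azzam--Tolsa theorem for vertical $\beta$-numbers in a non-commutative group.

In this paper we obtain both criteria with no assumption on the lower density. For Borel sets of finite Hausdorff measure in the relevant dimension, we prove the following.
\begin{enumerate}
\item In $\he^n$ and in codimension $k\le n$, rectifiability is equivalent to the existence of approximate tangent subgroups almost everywhere. It is even enough that one cone at almost every point has zero density (Theorem \ref{main1}). This answers the question left open in \cite{MSSC}. Versions for all Carnot groups are given in Theorems \ref{cones} and \ref{tangents}.
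\item In every Carnot group, and in every codimension up to the rank, finiteness of the square function of the vertical $\beta$-numbers implies rectifiability (Theorem \ref{main2}). For hypersurfaces in $\he^n$, $n\ge2$, the two properties are equivalent (Theorem \ref{main3}).
\item For every codimension $n<k\le2n$ there is a purely unrectifiable subset of $\he^n$ with an approximate tangent subgroup at each point (Theorem \ref{example}). So the range in (1) is optimal.
\end{enumerate}

Our decomposition into graphs parallels the geometric form of Stepanov's argument given by Di Marco, Pinamonti, Vittone and Zambanini \cite{DPVZ}. One works with a set rather than with a parametrization, cuts it into pieces on which a pointwise cone condition is uniform, extends each piece to a regular surface, and returns to the original set at density points. In \cite{DPVZ} the cones are empty, so the pieces are automatically intrinsic Lipschitz graphs. Here the hypotheses only bound masses, and the pieces must be extracted by estimating the mass of the points that have to be discarded.

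For tangents we adapt a covering argument of Federer, see \cite[Lemma 15.14]{Mat95}. Vertical projections are not Lipschitz, so we select balls in the group and count them through the volume of the tubes they generate; related estimates for projected balls appear in \cite{FS,AM1}. For square functions we use a stopping time in the manner of \cite{DS,Le}, and approximating surfaces with holes as in \cite{DT,NV}. The Euclidean proofs control these surfaces through parametrizations. We use defining functions instead, together with a first variation formula which shows that area and tilt change only quadratically from one scale to the next.

\section{Notation and preliminary results}

\begin{defi}
We identify a Carnot group $\G$ with its stratified Lie algebra $V_1\oplus\dots\oplus V_s$ by exponential coordinates. We write $0$ for the identity, $\delta_r$ for the dilations and $Q$ for the homogeneous dimension. The Lebesgue measure $|\cdot|$ is left and right invariant. We fix a scalar product on $V_1\equiv\R^q$ and denote by $d$ the Carnot--Carath\'eodory distance, by $B(p,r)$ its open balls, and we put $\|p\|=d(0,p)$. The projection $\pi:\G\to\R^q$ is a $1$-Lipschitz homomorphism. Given an orthonormal basis $X_1,\dots,X_q$ of left invariant horizontal fields and a map $F$ with values in $\R^k$, we denote by $\nabla_HF$ the $k\times q$ matrix $(X_iF^a)$. The map $F$ is of class $C^1_H$ if $F$ and $\nabla_HF$ are continuous; in this case
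\begin{equation}\label{pansu}
F(y)-F(x)=\nabla_HF(x)(\pi y-\pi x)+o(d(x,y))\qquad\text{as }y\to x.
\end{equation}
The \emph{Heisenberg group} $\he^n$ is $\R^{2n}\times\R$ with the product
\[
(z,t)(z',t')=\big(z+z',t+t'+\tfrac12\omega(z,z')\big),\qquad \omega\big((x,y),(x',y')\big)=x\cdot y'-x'\cdot y.
\]
Here $Q=2n+2$, and $\|(z,t)\|$ is comparable to $|z|+|t|^{1/2}$.
\end{defi}

\begin{defi}
A closed subgroup is \emph{homogeneous} if it is invariant under dilations. By its \emph{dimension} we always mean the Hausdorff dimension. Two homogeneous subgroups $\W,\V$ are \emph{complementary} if $\W\cap\V=\{0\}$ and $\W\V=\G$; their dimensions then add up to $Q$. A \emph{vertical subgroup of codimension $k$} is a subgroup $\T=\pi^{-1}(D)$, where $D\subset\R^q$ is a linear $(q-k)$-plane. It has dimension $Q-k$, and $\dist(y,x\T)=\dist(\pi y-\pi x,D)$.
\end{defi}

In $\he^n$, for $k\le n$, every homogeneous subgroup of dimension $Q-k$ is vertical and has a $k$-dimensional horizontal complement, see \cite{FSSC07,MSSC}.

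\begin{defi}
For a homogeneous subgroup $\V$ and $\alpha>0$ we define the \emph{cone}
\[
\cone(x,\V,\alpha)=\{y\in\G:\dist(y,x\V)<\alpha\,d(x,y)\}.
\]
A set $\Gamma$ is a \emph{$(\V,\alpha)$-graph} if $\Gamma\cap\cone(x,\V,\alpha)=\emptyset$ for all $x\in\Gamma$. The closure of such a set is again a $(\V,\alpha)$-graph. If $\V$ has a complement $\W$, the sets that are $(\V,\alpha)$-graphs for some $\alpha$ are the \emph{intrinsic Lipschitz graphs} of maps from subsets of $\W$ to $\V$, see \cite{FS}. The graph is \emph{entire} if the map is defined on all of $\W$.
\end{defi}

From now on $1\le m<Q$ is an integer, $E\subset\G$ is a Borel set with $\Ha^m(E)<\infty$, and $\mu=\Ha^m\res E$ unless otherwise stated. Here $\Ha^m$ is defined by sums of $m$-th powers of diameters, and $k=Q-m$.

\begin{defi}
The \emph{lower density} of $E$ at $x$ is $\liminf_{r\to0}r^{-m}\mu(B(x,r))$. A homogeneous subgroup $\T$ of dimension $m$ is an \emph{approximate tangent} to $E$ at $x$ if
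\[
\mu\big(B(x,r)\setminus\cone(x,\T,\alpha)\big)=o(r^m)\qquad\text{for every }\alpha>0.
\]
It is a \emph{strict tangent} to a set $Z$ at $x$ if $\dist(y,x\T)=o(d(x,y))$ as $Z\ni y\to x$.
\end{defi}

\begin{defi}
Let $k\le q$. A \emph{regular surface} of codimension $k$ is a set $\{F=0\}$, where $F\in C^1_H(U;\R^k)$, $U$ is open, and $\nabla_HF$ has rank $k$ everywhere. The set $E$ is \emph{rectifiable} if countably many such surfaces cover $\mu$-almost all of it.
\end{defi}

\begin{defi}
Let $k\le q$. For a Radon measure $\nu$ we set
\[
\beta_\nu(x,r)^2=\inf_L\frac1{r^{m+2}}\int_{B(x,r)}\dist(\pi y,L)^2\,d\nu(y),\qquad
J_\nu(x)=\int_0^1\beta_\nu(x,r)^2\,\frac{dr}r,
\]
where $L$ ranges over the affine $(q-k)$-planes of $\R^q$. We define $\beta^*_\nu(x,r)$ in the same way, using only the planes through $\pi x$. These numbers decrease when $\nu$ is restricted to a subset. Moreover $r^{m+2}\beta_\nu(x,r)^2$ increases with the ball, and $r^{m+2}\beta^*_\nu(x,r)^2$ increases with $r$.
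\end{defi}

\begin{rem}
Homogeneous left invariant distances are bi-Lipschitz equivalent. Hence the hypotheses and the conclusions of our theorems do not depend on the choice of $d$.
\end{rem}

We will use the following four known results.

\begin{teo}[{\cite[2.10.19]{Fed}}]\label{density}
The quantity $\limsup_{r\to0}r^{-m}\mu(B(x,r))$ belongs to $[1,2^m]$ for $\Ha^m$-a.e.\ $x\in E$, and vanishes for $\Ha^m$-a.e.\ $x\notin E$.
\end{teo}

\begin{teo}[Whitney extension, \cite{FSSC03,VP}]\label{whitney}
Let $Z\subset\G$ be compact and let $P$ be a continuous field of $k\times q$ matrices on $Z$. If $P(x)(\pi y-\pi x)=o(d(x,y))$ uniformly for $x,y\in Z$, then there is $F\in C^1_H(\G;\R^k)$ with $F=0$ and $\nabla_HF=P$ on $Z$.
\end{teo}

\begin{teo}[\cite{Vi}]\label{vittone}
Let $\G=\he^n$ and $k\le n$. Every intrinsic Lipschitz graph with respect to a horizontal $k$-dimensional subgroup is contained in an entire one. The set $E$ is rectifiable if and only if countably many such graphs cover $\mu$-almost all of it.
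\end{teo}

\begin{teo}[\cite{FS,CLY}]\label{cly}
Let $\Gamma\subset\he^n$ be an entire intrinsic Lipschitz graph of codimension one, $m=2n+1$ and $\sigma=\Ha^m\res\Gamma$. Then $\sigma(B(x,r))$ is comparable to $r^m$ for $x\in\Gamma$ and $r>0$. If $n\ge2$, there is $C=C(\Gamma)$ such that
\[
\int_{B(x,R)}\int_0^R\beta_\sigma(y,r)^2\,\frac{dr}r\,d\sigma(y)\le CR^m\qquad\text{for all }x\in\Gamma,\ R>0.
\]
\end{teo}

The next consequence of Theorem \ref{whitney} is essentially contained in \cite{FSSC01,MSSC}.

\begin{lemma}\label{strict}
Let $Z$ be a Borel set with $\Ha^m(Z)<\infty$ which has a vertical strict tangent of codimension $k$ at each of its points. Then $Z$ is rectifiable.
\end{lemma}
\begin{proof}
We may assume that $Z$ is compact. For a $k\times q$ matrix $P$ with orthonormal rows, let $e_j(x,P)$ be the supremum of $|P(\pi y-\pi x)|/d(x,y)$ over $y\in Z$ with $0<d(x,y)<1/j$, or $0$ if there is no such $y$. This function is lower semicontinuous, so $\{e_j\to0\}$ is a Borel set, and it projects onto $Z$. By von Neumann's selection theorem there is a measurable field $P$ with $e_j(x,P(x))\to0$ on $Z$. By the theorems of Lusin and Egorov, almost all of $Z$ is a countable union of compact sets to which Theorem \ref{whitney} applies.
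\end{proof}

\section{Proof of the tangent criterion}

\subsection{Cones of zero density in Carnot groups}
We begin with two properties of the tubes $B(x,\rho)\V$.

\begin{lemma}\label{tubes}
Let $\V$ be a homogeneous subgroup of dimension $Q-m$.
\begin{enumerate}
\item[(a)] For every $\alpha\in(0,1)$ there is $\sigma(\alpha)\in(0,\alpha)$ with the following property. If $x\ne y$, $\rho=\sigma(\alpha)d(x,y)$, and the tubes $B(x,\rho)\V$ and $B(y,\rho)\V$ meet, then $y\in\cone(x,\V,\alpha)$ and $x\in\cone(y,\V,\alpha)$.
\item[(b)] There is $c>0$ such that $|B(x,\rho)\V\cap B(x,2R)|\ge c\rho^mR^{Q-m}$ whenever $0<\rho\le R$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The statement is symmetric, and we may take $x=0$ and $\|y\|=1$. If it failed, there would be $b_i,b_i'\to0$ and $y_i\notin\cone(0,\V,\alpha)$ with $\|y_i\|=1$ and $y_ib_i'\in b_i\V$. A cluster point of $(y_i)$ would lie in $\V$ and have distance at least $\alpha$ from $\V$.

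(b) Take a maximal family of points $v_i\in\V\cap B(0,R)$ with $\|v_iv_l^{-1}\|\ge2\rho$ for $i\ne l$. The sets $(\V\cap B(0,2\rho))v_i$ cover $\V\cap B(0,R)$. The Haar measure of $\V$ is bi-invariant and $(Q-m)$-homogeneous, so there are at least $(R/2\rho)^{Q-m}$ points. The sets $B(x,\rho)v_i$ are disjoint, are contained in $B(x,2R)$, and have measure $|B(0,1)|\rho^Q$.
\end{proof}

\begin{teo}\label{cones}
Let $\G$ be a Carnot group. Assume that for $\mu$-a.e.\ $x$ there are $\alpha_x>0$ and a homogeneous subgroup $\V_x$ of dimension $Q-m$ such that
\begin{equation}\label{light}
\mu\big(B(x,r)\cap\cone(x,\V_x,\alpha_x)\big)=o(r^m).
\end{equation}
Then $\mu$-almost all of $E$ is covered by countably many $(\V_i,\alpha_i)$-graphs, where each $\V_i$ is one of the subgroups $\V_x$. Moreover $E$ has positive lower density $\mu$-almost everywhere.
\end{teo}
\begin{proof}
The argument has five steps.

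\step{1}{Reduce to a single cone}
Choose a countable subfamily of $\{\V_x\}$ which is dense for the Hausdorff distance between the intersections with $\overline B(0,2)$. If this distance between $\V$ and $\V'$ is less than $\alpha/2<1/2$, then $\cone(x,\V',\alpha/2)\subset\cone(x,\V,\alpha)$. It is therefore enough to cover the Borel set $A\subset E$ where \eqref{light} holds with a fixed pair $(\V,\alpha)$, $\alpha<1$. We omit $\V$ from the notation for cones, and put $\alpha'=\sigma(\alpha)/2$. In this proof $C$ depends only on $\G,\V,\alpha$.

Suppose that $A$ cannot be almost covered by countably many $(\V,\alpha')$-graphs, and let $\lambda>0$. By exhaustion and Egorov's theorem there are $r_0>0$ and a compact set $K\subset A$ of positive measure which meets each such graph in a null set and satisfies
\begin{equation}\label{uniform}
\mu\big(B(x,r)\cap\cone(x,\alpha)\big)\le\lambda r^m\qquad\text{for }x\in K,\ r<r_0.
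\end{equation}

\step{2}{Points that violate the cone condition lie in balls of small mass}
Fix $x_0\in K$ and $R<r_0/4$, and let $K_0=K\cap B(x_0,R)$. For $x\in K_0$ put
\[
h(x)=\sup\{d(x,y):y\in K_0\cap\cone(x,\alpha')\},
\]
with $\sup\emptyset=0$. The set $\{h=0\}$ is a $(\V,\alpha')$-graph, hence it is null.

If $h(x)>0$, choose $x^*\in K_0\cap\cone(x,\alpha')$ with $\ell:=d(x,x^*)>h(x)/2$. Let $y\in B(x,\alpha'\ell)$ and $\ell'=d(y,x^*)$, so that $\ell'\ge\ell/2$. The coset $x\V$ meets both $B(y,2\alpha'\ell')$ and $B(x^*,2\alpha'\ell')$. Lemma \ref{tubes}(a) gives $y\in\cone(x^*,\alpha)$. Applying \eqref{uniform} at $x^*$ we obtain
\begin{equation}\label{sparse}
\mu\big(B(x,\alpha'h(x)/2)\big)\le\lambda(2h(x))^m.
\end{equation}

\step{3}{Count these balls by means of tubes}
By the $5r$-covering lemma there are points $x_i\in K_0$ and radii $\rho_i=\alpha'h(x_i)/10>0$ such that the balls $B(x_i,\rho_i)$ are disjoint and the balls $B(x_i,5\rho_i)$ cover $\{h>0\}$. Let $T_i=B(x_i,\sigma(\alpha')\rho_i)\V$.

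Assume that $T_i$ meets $T_l$, with $l\ne i$. Since $d(x_i,x_l)\ge\max(\rho_i,\rho_l)$, each of the two points lies in the cone of aperture $\alpha'$ at the other. By the definition of $h$,
\[
\max(\rho_i,\rho_l)\le d(x_i,x_l)\le\min(h(x_i),h(x_l))=\frac{10}{\alpha'}\min(\rho_i,\rho_l).
\]
For fixed $i$, the corresponding balls $B(x_l,\rho_l)$ are disjoint, have radii comparable to $\rho_i$ and lie in $B(x_i,C\rho_i)$. So there are at most $C$ of them, and $\sum_i\mathbf 1_{T_i}\le C$. Integrating over $B(x_0,3R)$ and using Lemma \ref{tubes}(b), we get $\sum_i\rho_i^m\le CR^m$.

\step{4}{Reach a contradiction at a density point}
Step 3 and \eqref{sparse} give $\mu(K\cap B(x_0,R))\le C\lambda R^m$ for every $x_0\in K$ and every small $R$. If $\lambda$ was chosen with $C\lambda<1$, this contradicts Theorem \ref{density} applied to $K$. The covering statement follows.

\step{5}{Prove that the lower density is positive}
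Let $\Gamma$ be one of the graphs, of aperture $\alpha'$, and let $N$ be the set of points of $\Gamma\cap B(x_0,1)$ with zero lower density, where $x_0$ is arbitrary. Given $\lambda>0$, there are disjoint balls $B(x_i,\rho_i)$, with $x_i\in N$ and $\rho_i\le1$, such that the balls $B(x_i,5\rho_i)$ cover $N$ and $\mu(B(x_i,5\rho_i))\le\lambda\rho_i^m$. The tubes $T_i$ defined as in Step 3 are now pairwise disjoint, because $\Gamma$ is a graph. Hence $\mu(N)\le\lambda\sum_i\rho_i^m\le C\lambda$, and $N$ is null.
\end{proof}

\subsection{Approximate tangent subgroups}

\begin{teo}\label{tangents}
Let $\G$ be a Carnot group. Assume that at $\mu$-a.e.\ point $E$ has an approximate tangent $\T_x$ which admits a complement. Then $E$ has positive lower density $\mu$-almost everywhere. If the subgroups $\T_x$ are vertical, then $E$ is rectifiable.
\end{teo}
\begin{proof}
Let $\V_x$ be a complement of $\T_x$. By compactness of the unit sphere, $\cone(x,\V_x,\alpha)$ and $\cone(x,\T_x,\alpha)$ are disjoint for small $\alpha$. So \eqref{light} holds, and the first statement follows from Theorem \ref{cones}.

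Consequently, almost all of $E$ is covered by compact sets $Z_i\subset E$, at whose points $\T_x$ exists and $\mu(B(x,r))\ge c_ir^m$ for $r<c_i$, with $c_i>0$. Let $x,y\in Z_i$ and $\alpha\in(0,1)$, and suppose that $\dist(y,x\T_x)\ge2\alpha\ell$, where $0<\ell=d(x,y)<c_i$. Then $B(y,\alpha\ell/2)$ is contained in $B(x,2\ell)\setminus\cone(x,\T_x,\alpha)$ and has mass at least $c_i(\alpha\ell/2)^m$. For fixed $x$ and $\alpha$ this is impossible when $\ell$ is small. Thus $\T_x$ is a strict tangent to $Z_i$ at $x$, and Lemma \ref{strict} applies.
\end{proof}

We can now answer the question from \cite{MSSC}.

\begin{teo}\label{main1}
Let $1\le k\le n$, $m=2n+2-k$, and let $E\subset\he^n$ be a Borel set with $\Ha^m(E)<\infty$. The following are equivalent:
\begin{enumerate}
\item[(i)] $E$ is rectifiable;
\item[(ii)] $E$ has an approximate tangent at $\mu$-almost every point;
\item[(iii)] for $\mu$-a.e.\ $x$, condition \eqref{light} holds for some $\alpha_x>0$ and some horizontal $k$-dimensional subgroup $\V_x$.
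\end{enumerate}
Each of them implies that $E$ has positive lower density $\mu$-almost everywhere.
\end{teo}
\begin{proof}
Let $S=\{F=0\}$ be a regular surface. By \eqref{pansu}, $\pi^{-1}(\ker\nabla_HF(x))$ is a strict tangent to $S$ at $x$. By Theorem \ref{density}, $\mu(B(x,r)\setminus S)=o(r^m)$ for a.e.\ $x\in E\cap S$. So (i) implies (ii). Since $k\le n$, an approximate tangent has a horizontal complement, and (iii) follows from (ii) as in the previous proof. Finally, Theorems \ref{cones} and \ref{vittone} show that (iii) implies (i) and the last statement.
\end{proof}

\begin{rem}
A vertical subgroup of codimension one is always complemented by a horizontal line. Therefore, in every Carnot group, a set of finite $\Ha^{Q-1}$ measure is rectifiable if and only if it has vertical approximate tangents almost everywhere.
\end{rem}

\section{Proof of the square function criterion}

\subsection{Sufficiency in arbitrary Carnot groups}
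Throughout this subsection $1\le k\le q$, and a \emph{plane} is an affine $(q-k)$-plane in $\R^q$. The letter $C$ denotes constants depending only on $\G$ and $k$, while $C_\eta$ may also depend on a parameter $\eta\in(0,1/2)$. We need three auxiliary lemmas.

\begin{lemma}\label{centered}
If $\nu$ is a Radon measure with compact support, then
\[
\int\beta_\nu^*(x,r)^2\,d\nu(x)\le C\int\beta_\nu(x,4r)^2\,d\nu(x).
\]
\end{lemma}
\begin{proof}
Cover the support by balls $B(y,r)$ with $r$-separated centers. Let $L$ be an optimal plane for $B(y,2r)$ and $I=\int_{B(y,2r)}\dist(\pi\,\cdot,L)^2d\nu$. For $x\in B(y,r)$, the parallel plane through $\pi x$ gives
\[
r^{m+2}\beta_\nu^*(x,r)^2\le2I+2\nu(B(y,2r))\dist(\pi x,L)^2.
\]
The integral of the right hand side over $B(y,r)$ is at most $4I\nu(B(y,2r))$. We have $I\le(4r)^{m+2}\beta_\nu(x,4r)^2$ for all $x\in B(y,2r)$, and the balls $B(y,2r)$ have bounded overlap.
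\end{proof}

\begin{lemma}\label{stable}
Assume that $\nu(B(p,\rho))\le C\rho^m$ for all balls, and that $\nu(B(x,r))\ge\eta r^m$. Let $L,L'$ be planes with
\[
\int_{B(x,r)}\big(\dist(\pi y,L)^2+\dist(\pi y,L')^2\big)\,d\nu(y)\le b^2r^{m+2}.
\]
Then $\dist(z,L')\le C_\eta b\,(r+|z-\pi x|)$ for every $z\in L$.
\end{lemma}
\begin{proof}
Take $x=0$ and $r=1$. Let $H\subset\R^q$ be an affine subspace of codimension $k+1$ and $\rho<1$. By a volume count, the set $\{y\in B(0,1):\dist(\pi y,H)<\rho\}$ is covered by $C\rho^{k+1-Q}$ balls of radius $\rho$, so its mass is at most $C\rho$. Fix $\rho$ with $C\rho\le\eta/4$.

By Chebyshev's inequality, the points $y\in B(0,1)$ such that $\pi y$ is within $2b/\sqrt\eta$ of both planes have mass at least $3\eta/4$. Among them we can thus choose successively $y_0,\dots,y_{q-k}$ so that each $\pi y_i$ has distance at least $\rho$ from the affine hull of the previous ones. If $b$ is small in terms of $\eta$, the projections of these points on $L$ form an affine basis of $L$, in which $z$ has barycentric coordinates bounded by $C_\eta(1+|z|)$. This gives the estimate. For larger $b$ it is trivial.
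\end{proof}

We write a $k\times q$ matrix as $P=(P',P'')$, where $P'$ consists of the first $k$ columns, and use the Hilbert--Schmidt norm. For $\det P'>0$ we set
\[
\Phi_1(P)=\det P',\qquad\Phi_2(P)=\det P'\,\big|(P')^{-1}P''\big|^2.
\]

\begin{lemma}\label{variation}
Let $\Phi\in\{\Phi_1,\Phi_2\}$, let $\Omega\subset\G$ be a ball, $\chi\in C_c^\infty(\R^k)$, $F\in C^\infty(\G;\R^k)$ and $u\in C_c^\infty(\Omega;\R^k)$. Put $F_s=F+su$ and assume that $\det(\nabla_HF_s)'>0$ on $\overline\Omega$ for $s\in[0,1]$. Then
\[
\frac d{ds}\int_\Omega\chi(F_s)\Phi(\nabla_HF_s)=-\int_\Omega\chi(F_s)\sum_{a,i}u^aX_i\big[\partial_{ai}\Phi(\nabla_HF_s)\big].
\]
\end{lemma}
\begin{proof}
We have $\Phi(GP)=\det G\,\Phi(P)$ for $k\times k$ matrices $G$ close to the identity. Differentiating in $G$ gives $\sum_i\partial_{ai}\Phi(P)P_{bi}=\delta_{ab}\Phi(P)$. The derivative in the statement equals
\[
\int_\Omega\sum_a\partial_a\chi(F_s)\,u^a\,\Phi+\int_\Omega\chi(F_s)\sum_{a,i}\partial_{ai}\Phi\,X_iu^a.
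\]
Integrate by parts in the second integral, using that $X_i$ is divergence free. The terms where $X_i$ falls on $\chi(F_s)$ add up to $-\int\sum_{a,b,i}\partial_b\chi(F_s)\,X_iF_s^b\,\partial_{ai}\Phi\,u^a$. By the identity above, they cancel the first integral.
\end{proof}

\begin{teo}\label{main2}
Let $\G$ be a Carnot group of rank $q$, let $1\le k\le q$ and $m=Q-k\ge1$. Let $E\subset\G$ be a Borel set with $\Ha^m(E)<\infty$, and assume that $J_\mu(x)<\infty$ for $\mu$-a.e.\ $x$. Then $E$ is rectifiable and has positive lower density $\mu$-almost everywhere.
\end{teo}
\begin{proof}
Call a set $Z$ \emph{$\ve$-flat} if there is a linear plane $D$ with $\dist(\pi y-\pi x,D)\le\ve\,d(x,y)$ for all $x,y\in Z$. Steps 1 to 5 establish the following.

\smallskip
\noindent\textbf{Claim.} For every small $\ve>0$, each Borel subset of $E$ of positive measure contains a compact $2\ve$-flat set of positive measure, at whose points $E$ has positive lower density.

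\smallskip
We will choose $\eta$ small in terms of $\G$ and $k$, and then $\tau>0$ small in terms of $\ve$ and $\eta$. We put $r_j=2^{-j}$.

\step{1}{Make the hypothesis uniform}
By Theorem \ref{density}, the given subset contains a compact set $K$ of positive measure on which $J_\mu$ is bounded, and such that $\nu=\Ha^m\res K$ satisfies
\begin{equation}\label{growth}
\nu(B(p,r))\le2^{2m+1}r^m\qquad\text{for all }p\in\G,\ r>0.
\end{equation}
By Lemma \ref{centered}, $\int_0^{1/4}\beta^*_\nu(x,r)^2\,dr/r$ is finite $\nu$-a.e. Shrinking $K$, we can make the integral over some interval $(0,\bar r)$ as small as we wish at all points of $K$. Now apply Theorem \ref{density} to this smaller $K$, and translate and dilate a small ball of high density to $B(0,1)$. We keep \eqref{growth} and obtain
\begin{equation}\label{normal}
0\in K,\qquad\nu(B(0,1))\ge\tfrac12,\qquad\sum_{j\ge0}\beta^*_\nu(x,400r_j)^2\le\tau^2\quad\text{for all }x\in K.
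\end{equation}

\step{2}{Define a stopping time}
Let $K_0=K\cap B(0,1)$. For $x\in K_0$ and $j\ge0$, let $L_{x,j}$ be an optimal plane for $\beta_\nu(x,100r_j)$, and put $b_{x,j}=\beta_\nu(x,300r_j)\le C\tau$. Choose orthonormal coordinates $\pi=(z',z'')\in\R^k\times\R^{q-k}$ such that $L_{0,0}$ is parallel to $D=\{z'=0\}$, and take the corresponding fields $X_i$.

We say that $(x,j)$ is \emph{dense} if $\nu(B(x,40r_j))\ge\eta r_j^m$. We say that it is \emph{good} if it is dense and $\pi^{-1}(L_{x,j})$ is the zero set of a map
\[
A_{x,j}=z'-S_{x,j}z''-c_{x,j}\qquad\text{with }|S_{x,j}|\le\ve.
\]
Let $(x,j)$ and $(y,j')$ be good, with $j'\in\{j-1,j\}$ and $d(x,y)\le20r_j$. Then $B(x,40r_j)\subset B(y,100r_{j'})\subset B(x,300r_j)$. Lemma \ref{stable} on $B(x,40r_j)$ gives
\begin{equation}\label{compare}
|A_{x,j}(p)-A_{y,j'}(p)|\le C_\eta b_{x,j}\big(r_j+d(x,p)\big)\qquad\text{for all }p\in\G.
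\end{equation}
Comparing in the same way $L_{x,j}$ with an optimal plane for $\beta^*_\nu(x,400r_j)$, we get
\begin{equation}\label{through}
|A_{x,j}(x)|\le C_\eta\tau r_j.
\end{equation}

Every pair $(x,0)$ is dense. It is also good for small $\tau$, as one sees by comparing $L_{x,0}$ with $L_{0,0}$. Let $n(x)\in\{0,1,\dots,\infty\}$ be the supremum of the $j$ such that $(x,0),\dots,(x,j)$ are all good. If $n=n(x)<\infty$, then
\begin{equation}\label{alternative}
\nu(B(x,20r_n))\le\eta r_n^m\qquad\text{or}\qquad|S_{x,n}|\ge\ve/2.
\end{equation}
Indeed, the first inequality holds if $(x,n+1)$ is not dense. Otherwise, by Lemma \ref{stable}, $L_{x,n+1}$ is a graph whose slope is within $C_\eta\tau$ of $S_{x,n}$, and this slope must exceed $\ve$ in norm.

\step{3}{Construct defining functions for the stopped points}
Let $\{x_i\}_{i\in I}\subset K_0$ be a finite family with $n_i=n(x_i)<\infty$, such that the balls $B(x_i,4r_{n_i})$ are disjoint. We write $A_{i,j}$ and $b_{i,j}$ for $A_{x_i,j}$ and $b_{x_i,j}$. Put $M=\max n_i$ and $I_j=\{i:n_i\ge j\}$, and let $N_j\subset I_j$ index a maximal $r_j$-separated subset of $\{x_i\}_{i\in I_j}$.

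Fix $\psi\in C_c^\infty(B(0,6))$ with $0\le\psi\le1$ and $\psi=1$ on $B(0,5)$. Order $N_j$, and for $l\in N_j$ set
\[
\psi_{l,j}(p)=\psi\big(\delta_{1/r_j}(x_l^{-1}p)\big),\qquad\varphi_{l,j}=\psi_{l,j}\prod_{l'<l}(1-\psi_{l',j}).
\]
Then $\sum_l\varphi_{l,j}=1$ on $B(x_i,4r_j)$ for every $i\in I_j$. We define $F_{-1}=A_{0,0}$, where this symbol refers to the point $0\in K_0$, and
\[
F_j=F_{j-1}+u_j,\qquad u_j=\sum_{l\in N_j}\varphi_{l,j}\,(A_{l,j}-F_{j-1})\qquad(0\le j\le M).
\]
Denote by $[f]_{i,j}$ the Euclidean $C^2$ norm on $B(0,8)$ of the map $p\mapsto r_j^{-1}f(x_i\delta_{r_j}p)$. We have
\begin{equation}\label{close}
[F_{j-1}-A_{i,j}]_{i,j}+[F_j-A_{i,j}]_{i,j}\le C_\eta b_{i,j}\qquad\text{for }i\in I_j.
\end{equation}
To see this, let $j\ge1$. On $B(x_i,8r_j)=B(x_i,4r_{j-1})$ we can write
\[
F_{j-1}-A_{i,j}=\sum_{l\in N_{j-1}}\varphi_{l,j-1}(A_{l,j-1}-A_{i,j}).
\]
At most $C$ terms are nonzero there, and they satisfy $d(x_l,x_i)\le20r_j$. The rescaled cutoffs have $C^2$ norm at most $C$, and the differences are affine functions of $\pi$. So \eqref{compare} bounds the first term of \eqref{close}. For $j=0$ this bound is \eqref{compare} with $y=0$. The second term is estimated in the same way from
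\[
F_j-A_{i,j}=\Big(1-\sum_l\varphi_{l,j}\Big)(F_{j-1}-A_{i,j})+\sum_l\varphi_{l,j}(A_{l,j}-A_{i,j}).
\]

Since $\nabla_HA_{i,j}=(\mathrm{Id},-S_{x_i,j})$, it follows by induction on $j$ that $|\nabla_HF-(\mathrm{Id},0)|\le2\ve$ on all of $\G$, for every convex combination $F$ of $F_{j-1}$ and $F_j$. Moreover
\begin{equation}\label{frozen}
F_M=F_{n_i}\qquad\text{on }B(x_i,r_{n_i}).
\end{equation}
Indeed, for $j>n_i$ the map $u_j$ is supported within distance $3r_{n_i}$ of points $x_l$ with $l\ne i$, and $d(x_i,x_l)\ge4r_{n_i}$.

\step{4}{Estimate area and tilt}
Fix $\chi\in C_c^\infty(\R^k)$ with $\chi\ge0$ and $\int\chi=1$, supported in a ball around the origin of radius much smaller than $r_M$. For $i\in I_j$ and any convex combination $F$ of $F_{j-1}$ and $F_j$ we have
\begin{equation}\label{leray}
\int_{B(x_i,6r_j)}\chi(F)\le Cr_j^m,\qquad\int_{B(x_i,r_j)}\chi(F)\ge\frac1Cr_j^m.
\end{equation}
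In fact, by \eqref{through} and \eqref{close}, the map $G(p)=r_j^{-1}F(x_i\delta_{r_j}p)$ is within $C\ve$ of $z'$ in $C^1(B(0,8))$. Hence, on each Euclidean cube in $B(0,8)$, replacing the coordinates $z'$ by $G$ is a change of variables $C^1$-close to the identity. We use it on finitely many fixed cubes covering $\overline B(0,6)$ for the upper bound, and on one fixed cube centered at $0$ and contained in $B(0,1)$ for the lower bound. The dilation contributes the factor $r_j^{Q-k}=r_j^m$.

For $a=1,2$ let
\[
\En_a(F)=\int_{B(0,8)}\chi(F)\,\Phi_a(\nabla_HF).
\]
The integrands are nonnegative for our maps, $\En_1(F_{-1})\le C$, and $\En_2(F_{-1})=0$. The support of $u_j$ is covered by the balls $B(x_l,6r_j)$, $l\in N_j$. Second horizontal derivatives of $A_{l,j}$ vanish, so on such a ball \eqref{close} gives
\[
|u_j|\le C_\eta b_{l,j}r_j,\qquad|X_iX_{i'}(F_{j-1}+su_j)|\le C_\eta b_{l,j}/r_j\qquad(0\le s\le1).
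\]
Lemma \ref{variation} and \eqref{leray} now yield
\[
|\En_a(F_j)-\En_a(F_{j-1})|\le C_\eta\sum_{l\in N_j}b_{l,j}^2r_j^m
\le C_\eta\int_{B(0,41)}\beta_\nu(y,400r_j)^2\,d\nu(y).
\]
For the last inequality we used that $(x_l,j)$ is dense, that $b_{l,j}\le C\beta_\nu(y,400r_j)$ for $y\in B(x_l,40r_j)$, and that these balls have bounded overlap. Summing over $j$ and using \eqref{growth} and \eqref{normal}, we find
\[
\En_1(F_M)\le C+C_\eta\tau^2,\qquad\En_2(F_M)\le C_\eta\tau^2.
\]
By \eqref{close} and \eqref{frozen}, on $B(x_i,r_{n_i})$ we have $\Phi_1(\nabla_HF_M)\ge1/2$, and also $\Phi_2(\nabla_HF_M)\ge\ve^2/C$ if $|S_{x_i,n_i}|\ge\ve/2$. These balls are disjoint. The lower bound in \eqref{leray} therefore gives
\begin{equation}\label{packing}
\sum_{i\in I}r_{n_i}^m\le C+C_\eta\tau^2,\qquad\sum_{i:\ |S_{x_i,n_i}|\ge\ve/2}r_{n_i}^m\le C_\eta\tau^2\ve^{-2}.
\end{equation}

\step{5}{Prove the Claim}
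Choose points $x_i$ with $n_i=n(x_i)<\infty$ such that the balls $B(x_i,4r_{n_i})$ are disjoint and the open set $U=\bigcup_iB(x_i,20r_{n_i})$ contains $\{n<\infty\}$. Estimate \eqref{packing} holds for all finite subfamilies, hence for the whole family. By \eqref{alternative} and \eqref{growth},
\[
\nu(U)\le\eta\,(C+C_\eta\tau^2)+C_\eta\tau^2\ve^{-2}\le\tfrac14,
\]
if first $\eta$ and then $\tau$ are small enough. So $K_0\setminus U$ contains a compact set $Z$ of positive measure, and $n=\infty$ on $Z$. In particular $E$ has positive lower density on $Z$.

For distinct $x,y\in Z$ choose $j\ge0$ with $r_j\le d(x,y)\le2r_j$. By \eqref{compare} and \eqref{through}, $|A_{x,j}(x)|+|A_{x,j}(y)|\le C_\eta\tau r_j$. Thus $|z'(y)-z'(x)|\le(\ve+C_\eta\tau)\,d(x,y)$, and $Z$ is $2\ve$-flat.

\step{6}{Let the flatness parameter tend to zero}
By the Claim and exhaustion, $E$ has positive lower density almost everywhere. Also, given $\theta>0$ and $l\ge1$, there is a finite disjoint union $Z_l\subset E$ of compact $(1/l)$-flat sets with $\mu(E\setminus Z_l)\le2^{-l}\theta$. Let $Z=\bigcap_lZ_l$. For $x\in Z$, let $D_l$ be the plane of the piece of $Z_l$ containing $x$. All points of $Z$ close enough to $x$ belong to that piece. Hence, for any cluster point $D_\infty$ of $(D_l)$, the subgroup $\pi^{-1}(D_\infty)$ is a strict tangent to $Z$ at $x$. By Lemma \ref{strict}, $Z$ is rectifiable. Since $\mu(E\setminus Z)\le\theta$ and $\theta$ is arbitrary, so is $E$.
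\end{proof}

\begin{rem}
The proof uses neither complementary subgroups nor a Rademacher theorem. In particular, Theorem \ref{main2} holds in $\he^n$ also for $n<k\le2n$, where approximate tangents are not sufficient by Theorem \ref{example} below.
\end{rem}

\subsection{Necessity for hypersurfaces in Heisenberg groups}
The converse follows from Theorem \ref{cly} by a decomposition in the spirit of \cite{To}.

\begin{teo}\label{main3}
Let $n\ge2$, $m=2n+1$, and let $E\subset\he^n$ be a Borel set with $\Ha^m(E)<\infty$. Then $E$ is rectifiable if and only if $J_\mu(x)<\infty$ for $\mu$-a.e.\ $x$.
\end{teo}
\begin{proof}
By Theorems \ref{main2} and \ref{vittone}, it suffices to show that $J_\mu<\infty$ $\sigma$-almost everywhere, where $\sigma=\Ha^m\res\Gamma$ and $\Gamma$ is an entire intrinsic Lipschitz graph of codimension one. Constants may now depend on $\Gamma$.

Let $y\mapsto\bar y$ be a Borel nearest point map onto $\Gamma$, and let $\nu$ be the image of $\mu$. By the maximal inequality on $\Gamma$, the compact sets
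\[
Z=Z_\lambda=\{x\in\Gamma:\|x\|\le\lambda,\ \nu(B(x,r))\le\lambda r^m\text{ for all }r>0\}
\]
exhaust $\sigma$-almost all of $\Gamma$ as $\lambda\to\infty$. Fix $\lambda$ with $Z\neq\emptyset$ and put $\rho=\dist(\cdot,Z)$. For $w\in Z$ let $\kappa_w$ be the Dirac mass at $w$. For $w\in\Gamma\setminus Z$ let $\kappa_w$ be the restriction of $\sigma$ to $B(w,\rho(w)/2)$, normalized to have mass one. Then
\begin{equation}\label{spread}
\int\kappa_w\,d\nu(w)\le C\lambda\,\sigma.
\end{equation}
Indeed, $\nu\res Z\le C\lambda\sigma$ by the definition of Hausdorff measure. If $p\in B(w,\rho(w)/2)$, then $\rho(w)$ is comparable to $\rho(p)$, and $w$ lies in the ball of radius $3\rho(p)$ around a point of $Z$ nearest to $p$. So the remaining part has density at most $C\lambda$ at $p$.

Let $x\in Z$ and $y\in B(x,r)$. The measure $\kappa_{\bar y}$ is supported in $\overline B(y,2\rho(y))\subset B(x,3r)$. Hence for every plane $L$,
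\[
\dist(\pi y,L)^2\le8\rho(y)^2+2\int_{B(x,3r)}\dist(\pi p,L)^2\,d\kappa_{\bar y}(p).
\]
Integrating in $y$ and using \eqref{spread}, we obtain
\[
\beta_\mu(x,r)^2\le C\lambda\,\beta_\sigma(x,3r)^2+8r^{-m-2}\int_{B(x,r)}\rho^2\,d\mu.
\]
We integrate this over $Z\times(0,1)$ with respect to $d\sigma\,dr/r$. The first term gives a finite contribution by Theorem \ref{cly}. By Fubini's theorem, the second gives at most
\[
C\int_{\{\rho>0\}}\rho(y)^2\int_{\rho(y)}^\infty r^{-3}\,dr\,d\mu(y)\le C\mu(E).
\]
Thus $J_\mu$ is $\sigma$-integrable on $Z$.
\end{proof}

\begin{rem}
We do not claim the converse of Theorem \ref{main2} in other cases. In $\he^1$ the Carleson estimate of Theorem \ref{cly} is false, see \cite{CLY2}.
\end{rem}

\section{A counterexample in high codimension}

Kozhevnikov \cite{Ko} and Antonelli and Young \cite{AY} showed that small horizontal oscillations can change the measure of a vertical curve in $\he^1$. We use this mechanism to lower the density, insert a large oscillation while the set is sparse, and then raise the density again.

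\begin{teo}\label{example}
Let $n<k\le2n$ and $m=2n+2-k$. There is a compact set $E\subset\he^n$ with $0<\Ha^m(E)<\infty$ such that
\begin{enumerate}
\item[(i)] a fixed vertical subgroup of codimension $k$ is an approximate tangent at every point of $E$;
\item[(ii)] the lower density of $E$ vanishes at every point;
\item[(iii)] $\Ha^m(E\cap S)=0$ for every regular surface $S$ of codimension $k$.
\end{enumerate}
\end{teo}
\begin{proof}
We first build a curve in $\he^1$, and then multiply it by a horizontal cube.

\step{1}{Construct the curve}
We define numbers $v_j\ge1$ in cycles, starting from $v_0=1$. In the $l$-th cycle we multiply repeatedly by $1+1/(l+4)$ until the value exceeds $l$, repeat the last value once, and then retrace the same values back to $1$. Let $\mathcal B$ be the set of indices at which a value is repeated, and let $c_j=v_j-v_{j-1}$. Then $|c_j|\le v_{j-1}/4$, $c_j/v_j\to0$, $v_j=1$ infinitely often, and $v_j\to\infty$ along $\mathcal B$.

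For $j\notin\mathcal B$ choose $a_j=|b_j|=(2|c_j|)^{1/2}$ with $a_jb_j=-2c_j$. For $j\in\mathcal B$ put $a_j=v_j^{1/2}$ and $b_j=0$. Given frequencies $1=\lambda_0<\lambda_1<\cdots$, define
\[
\zeta_j(s)=\lambda_j^{-1/2}(a_j\cos\lambda_js,\ b_j\sin\lambda_js),\qquad\gamma_0(s)=(0,s),\qquad\gamma_j(s)=\gamma_{j-1}(s)\,(\zeta_j(s),0).
\]
Write $\gamma_j(s)^{-1}\gamma_j(s')=(Z_j,T_j)$ and $h=s'-s$. The group law gives
\[
Z_j=Z_{j-1}+\zeta_j(s')-\zeta_j(s),\qquad
T_j=T_{j-1}+c_j\frac{\sin\lambda_jh}{\lambda_j}+\tfrac12\omega\big(Z_{j-1},\zeta_j(s)+\zeta_j(s')\big).
\]
We have $|Z_{j-1}|\le|h|\sum_{i<j}a_i\lambda_i^{1/2}$. So we can choose $\lambda_j$ inductively so large that the last term is at most $2^{-j}|h|/100$ in absolute value, and
\begin{equation}\label{lacunary}
(\lambda_{j-1}/\lambda_j)^{1/4}\Big(1+\sum_{i\le j}(a_i+|c_i|)\Big)\le2^{-j}/100.
\end{equation}
Then $\gamma_j$ converges uniformly to a curve $\gamma$. We write $\gamma(s)^{-1}\gamma(s')=(Z,T)$.

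\step{2}{Estimate the increments}
Let $h_j=(\lambda_j\lambda_{j+1})^{-1/2}$, so that $h_j\le h_{j-1}/2$. We restrict $s$ to $[0,h_0]$, and say that $h$ has \emph{level} $j$ if $h_j<|h|\le h_{j-1}$. In this case $\lambda_i|h|\le(\lambda_{j-1}/\lambda_j)^{1/2}$ for $i<j$, and $\lambda_i|h|\ge(\lambda_i/\lambda_{i-1})^{1/2}$ for $i>j$. Using \eqref{lacunary} and $|\zeta_i(s')-\zeta_i(s)|\le a_i\min(\lambda_i^{1/2}|h|,2\lambda_i^{-1/2})$, we obtain
\begin{equation}\label{increments}
\Big|\frac Th-v_{j-1}-c_j\frac{\sin\lambda_jh}{\lambda_jh}\Big|\le\frac1{10},\qquad
\big|Z-\zeta_j(s')+\zeta_j(s)\big|\le2^{-j}|h|^{1/2}.
\end{equation}
Thus $|T|$ is comparable to $v_j|h|$, and
\begin{equation}\label{horizontal}
|Z|\le(2a_j+2^{-j})|h|^{1/2}\le C(v_j|h|)^{1/2}.
\end{equation}

\step{3}{Define the set and compute its measure}
Let $\ell=2n-k\le n-1$, so that $m=\ell+2$. We place $\gamma$ in the copy of $\he^1$ with coordinates $x_1,y_1,t$. Let $D\equiv\R^\ell$ be the span of the coordinates $x_2,\dots,x_{\ell+1}$; it is a horizontal subgroup commuting with this copy. Let $E$ be the image of $[0,1]^\ell\times[0,h_0]$ under $\Psi(u,s)=u\,\gamma(s)$. By Step 2, if $h$ has level $j$, then
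\begin{equation}\label{metric}
C^{-1}d\big(\Psi(u,s),\Psi(u',s')\big)\le|u'-u|+(v_j|h|)^{1/2}\le C\,d\big(\Psi(u,s),\Psi(u',s')\big).
\end{equation}
Since $v_j\ge1$, the preimage of a ball of radius $r$ has Lebesgue measure at most $Cr^m$. On the other hand, the sequence $v_jh_{j-1}$ is decreasing. So, if $v_j=1$ and $\rho^2=h_{j-1}$, a box with $\ell$ sides of length $\rho$ and last side of length $\rho^2$ has an image of diameter at most $C\rho$. This happens for arbitrarily small $\rho$. Hence $\mu=\Ha^m\res E$ is comparable to the image of Lebesgue measure under $\Psi$, and $0<\Ha^m(E)<\infty$.

\step{4}{Prove (i) and (ii)}
Let $\T=\pi^{-1}(D)$ and $x=\Psi(u,s)$. The distance of $\Psi(u',s')$ from $x\T$ is $|Z|$. For $j\notin\mathcal B$ we have $a_j^2/v_j\to0$. By \eqref{horizontal} and \eqref{metric}, for fixed $\alpha$ and small $r$, every point of $E\cap B(x,r)\setminus\cone(x,\T,\alpha)$ other than $x$ corresponds to a level $j\in\mathcal B$, which is large when $r$ is small. Such a point satisfies $|u'-u|\le Cr$ and $|h|\le Cr^2/v_j$. Since $v_j\to\infty$ along $\mathcal B$, these points have measure $o(r^m)$. This proves (i).

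The sequence $v_jh_j$ is also decreasing. Hence, if $r^2=c\,v_jh_j$ with $c$ small, all points of $E\cap B(x,r)$ have $|h|\le h_j$. Then $\mu(B(x,r))\le Cr^m/v_j$, and (ii) follows by taking $j\in\mathcal B$.

\step{5}{Prove (iii)}
Suppose that $A=\Psi^{-1}(S)$ has positive measure for a regular surface $S=\{F=0\}$. By Fubini's theorem there is $(u,s)\in A$ such that $u$ and $s$ are density points of the corresponding sections of $A$. Let $D'=\ker\nabla_HF(\Psi(u,s))$, a space of dimension $\ell$. Varying $u$ and using \eqref{pansu}, we get $D\subset D'$.

For large $j\in\mathcal B$ there is $s'$ with $(u,s')\in A$, $|h|\le2\pi/\lambda_j$ and $|\cos\lambda_js'-\cos\lambda_js|\ge1/2$. Then $|h|\ge1/(2\lambda_j)$, so $h$ has level $j$. By \eqref{increments} and \eqref{metric},
\[
|Z|\ge\tfrac14(v_j/\lambda_j)^{1/2}\ge C^{-1}d\big(\Psi(u,s),\Psi(u,s')\big).
\]
By \eqref{pansu} again, $D'$ contains a nonzero vector of the $(x_1,y_1)$-plane. Hence $\dim D'\ge\ell+1$, a contradiction.
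\end{proof}

\end{document}
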